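\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{mainth}{Main Theorem}
\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[subsubsection]{Remark}

\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\NN{\mathbb N}\def\PP{\mathbb P}
\def\AA{\mathbb A}\def\TT{\mathbb T}\def\SS{\mathbb S}\def\GG{\mathbb G}
\def\cO{\mathcal O}\def\cC{\mathcal C}\def\cP{\mathcal P}\def\cV{\mathcal V}
\def\cE{\mathcal E}\def\cM{\mathcal M}\def\cX{\mathcal X}\def\cG{\mathcal G}
\def\cB{\mathcal B}\def\fX{\mathfrak X}
\def\oM{\overline M}\def\hY{\widehat Y}\def\kcirc{k^\circ}
\def\Spec{\operatorname{Spec}}\def\Aut{\operatorname{Aut}}\def\ord{\operatorname{ord}}
\def\GL{\operatorname{GL}}\def\Fr{\operatorname{Fr}}\def\Map{\operatorname{Map}}
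\def\gp{{\rm gp}}

\begin{document}

\title{Log smooth reduction up to a universal homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study models of varieties of any dimension over an algebraically closed valued field of arbitrary rank and positive residue characteristic. We prove that, after a birational modification (and a purely inseparable extension in equal characteristic), every variety has a proper log smooth model which is an Artin stack with infinitesimal stabilizers. This stack is universally homeomorphic to a projective scheme. There are two new tools: Galois alterations on which the whole group, wild inertia included, acts toroidally, and a procedure that degenerates the inertia groups of such an action to infinitesimal group schemes.
\end{abstract}

\maketitle

\section{Introduction}

H\"ubner and Temkin \cite{HT} describe adic curves over affinoid fields of any rank by means of a semistable reduction theorem, and they point to higher dimensions as the next task. The analogue of their theorem in higher dimensions is the log smooth reduction conjecture, which is open in positive residue characteristic. In this paper we prove its birational form up to a universal homeomorphism, with no restriction on the dimension or on the prime.

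Recall that a finite group scheme over a field is \emph{infinitesimal} if it has only one geometric point. Toric schemes over valuation rings are recalled in \S\ref{toricsec}.

\begin{mainth}
Let $k$ be an algebraically closed field with a valuation ring $\kcirc$ of arbitrary rank and of residue characteristic $p>0$. Let $\cX_0$ be an integral, flat and projective $\kcirc$-scheme, and let $Z$ be a proper closed subset of its generic fiber. Then there are an integral, flat and proper Artin $\kcirc$-stack $\fX$, an integral projective $\kcirc$-scheme $\cX$, and morphisms $\fX\to\cX\to\cX_0$ with the following properties.

(i) The stack $\fX$ is log smooth over $\kcirc$. More precisely, it has a smooth morphism to the quotient of a toric $\kcirc$-scheme by its torus. The generic fiber $\fX_k$ is smooth, its boundary has normal crossings, and this boundary contains the preimage of $Z$.

(ii) All stabilizers of $\fX$ are infinitesimal, and $\fX\to\cX$ is a proper universal homeomorphism.

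(iii) If ${\rm char}(k)=0$, then $\cX\to\cX_0$ is birational and $\fX_k=\cX_k$. If ${\rm char}(k)=p$, then $\cX\to\cX_0$ is a purely inseparable alteration.
\end{mainth}

\subsection{Motivation}
In residue characteristic zero log smooth models exist by \cite{KKMS}, \cite{AK} and \cite{ALT}. In general one has de Jong's Galois alterations \cite{dJ1}, \cite{dJ2}, which give a log smooth scheme $Y$ with a finite group $G$. One can then work with the stack $[Y/G]$ or with the scheme $Y/G$, but the two have different \'etale topologies. The singularities of $Y/G$ have local fundamental groups and torsion in local cohomology which do not occur on log smooth schemes.

The part of $G$ which is prime to $p$ can be removed by torification, see \cite{AdJ}, \cite{IT} and \cite{Bergh}. This leads to alterations of $p$-power degree \cite{Tdist}, but it leaves the wild part untouched. Temkin's inseparable local uniformization \cite{Tinsep} leaves the \'etale topology of the function field unchanged, but it is local on the space of valuations and it concerns equal characteristic. Resolution of singularities in characteristic large compared with the dimension was announced recently in \cite{PS}.

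The Main Theorem removes all \'etale stabilizers, the wild ones included. In mixed characteristic it produces a projective model $\cX$ of the given function field whose \'etale topology is that of a log smooth object, see Remark~\ref{etalerem}.

\begin{rem}
We do not prove the log smooth reduction conjecture itself. Infinitesimal stabilizers remain, and the generic fiber may be modified even if it is smooth.
\end{rem}

\subsection{Overview of the paper}
In Section~\ref{altsec} we construct Galois alterations on which the inertia groups are constant along the logarithmic strata, see Theorem~\ref{altth}. We follow de Jong's induction by curve fibrations. The difficulty is that marking the fixed points of the group enlarges the group and creates new fixed points. This process stops for two reasons. New components of the fibers are rational, so a wild automorphism fixes only one point on them. Tame fixed points are all caught at once by marking the roots of the Hasse derivatives of a single polynomial. The use of derivatives recalls Belyi's argument as it is used by Bogomolov and Pantev \cite{BP}.

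In Section~\ref{stacksec} we degenerate the inertia groups, see Theorem~\ref{stackth}. The guiding example is an automorphism $\sigma$ of order $p$ such that $\sigma-1$ is divisible by an invariant function $\lambda$. The action of $\ZZ/p$ then extends to an Oort--Tate group scheme \cite{OT}, which is infinitesimal over $\lambda=0$. For general groups we use orders similar to those of Larson \cite{Larson}. To globalize, we encode them in one equivariant vector bundle and take a relative coarse space in the spirit of \cite{AOV}.

In Section~\ref{valsec} we pass to valuation rings and deduce the Main Theorem.

\subsection{Conventions}
The prime $p$ and the algebraically closed field $k$, of characteristic $0$ or $p$, are fixed. Until Section~\ref{valsec} all schemes that we construct are of finite type over $\ZZ_{(p)}$, and the valuation of $k$ plays no role. We write $\kappa(Y)$ for the function field of $Y$. Points are geometric points, and $\cO_y$ is the strict henselization at $y$. The \emph{inertia group} $G_y$ is the stabilizer of the geometric point $y$. For an integral subscheme $E$, the group $G_E$ is the inertia group of its generic point. We refer to \cite{Kato1} and \cite{Kato2} for logarithmic geometry.

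\section{Toroidal alterations}\label{altsec}

\subsection{Toroidal actions}

\subsubsection{Log regular schemes}
Let $Y$ be an integral log regular scheme. Its log structure $M$ consists of the functions which are invertible outside the boundary. We always assume that $p$ is either zero or invertible outside the boundary. A rational function is \emph{monomial} if it is invertible outside the boundary.

Let $I_y\subset\cO_y$ be the ideal generated by the non-units of $M_y$. The local stratum $\Sigma_y=\Spec(\cO_y/I_y)$ is regular and lies over a field. A \emph{log blow-up} is the normalized blow-up of an ideal which is locally generated by monomials.

\subsubsection{Characters}
A faithful action of a finite group $G$ on the log scheme $Y$ is \emph{toroidal} if each $G_y$ acts trivially on $\oM_y$ and on $\Sigma_y$. The property passes to subgroups.

Assume that the action is toroidal. For $m\in\oM_y^\gp$ with a lift $x$, the class of $\sigma x/x$ modulo $I_y$ defines a character $\chi_m$ of $G_y$. Since $\cO_y/I_y$ is a domain containing a field, its roots of unity inject into the residue field. So we view $\chi_m$ as a character with values in $\kappa(y)^\times$. Let $P_y$ be the common kernel of all $\chi_m$.

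\begin{lem}\label{torlem}
Assume that the action is toroidal.

(i) The group $P_y$ is trivial if $y$ has characteristic $0$. Otherwise it is the set of all elements of $G_y$ of $p$-power order.

(ii) Let $Y'\to Y$ be an equivariant log blow-up and let $y'$ lie over $y$. Then the action on $Y'$ is toroidal, and $\sigma\in G_y$ lies in $G_{y'}$ if and only if $\chi_m(\sigma)=1$ for all $m$ in the kernel of $\oM^\gp_y\to\oM^\gp_{y'}$. In particular, $P_{y'}=P_y$.

(iii) The same criterion holds for a generization $y'\in Y$ of $y$, provided that the order of $\sigma$ is invertible at $y$.
\end{lem}
\begin{proof}
An automorphism of a Noetherian local ring, of finite invertible order, is trivial if it acts unipotently on the cotangent space and trivially on the residue field. Applying this to $\cO_y$ gives (i). Applying it to the closure of the stratum of $y'$ gives the non-obvious direction of (iii).

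In (ii) the map $\oM^\gp_y\to\oM^\gp_{y'}$ is surjective, and $\Sigma_{y'}$ is a strict localization of the torus over $\Sigma_y$ whose character lattice is the kernel. An element $\sigma\in G_y$ acts on this torus as the translation by the roots of unity $\chi_m(\sigma)$. Such a translation is either trivial or has no fixed points.
\end{proof}

\subsubsection{Toroidal models}
Let $K/k$ be a finitely generated extension, $L/K$ a finite normal extension, and $G=\Aut(L/K)$. A \emph{toroidal model} of $L/K$ consists of the following data:
\begin{itemize}
\item a log smooth morphism $Y\to B$ of integral, log regular, projective $\ZZ_{(p)}$-schemes, where $B$ is regular with a strict normal crossings boundary;
\item a toroidal action of $G$ on $Y$ over $B$;
\item an embedding $\kappa(B)\subset k$ and an equivariant identification of $L$ with the fraction field of $\kappa(Y)\otimes_{\kappa(B)}k$.
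\end{itemize}

\begin{theor}\label{altth}
Let $K/k$ be a finitely generated extension and let $\Phi$ be a finite set of non-zero elements algebraic over $K$. Then there is a finite normal extension $L/K$ containing $\Phi$ with the following property. For every finite set $\Psi\subset k^\times$, there is a toroidal model of $L/K$ on which all elements of $\Phi\cup\Psi$ are monomial.
\end{theor}

\begin{rem}\label{domrem}
Suppose that the ratios of the coordinates of a rational map from $Y$ to a projective space are monomial. Blow up the product of the $G$-conjugates of its base ideal. By Lemma~\ref{torlem} we get a new toroidal model. On it the map is a morphism, and the preimages of the coordinate hyperplanes lie in the boundary.
\end{rem}

\subsection{Galois covers of the line}
Fix a finitely generated extension $K_0/k$ and a finite Galois extension $L_0/K_0(t)$. Let $\varphi\colon C\to\PP^1$ be the cover of smooth projective curves over $K_0^a$ given by $L_0K_0^a/K_0^a(t)$. Let $\Gamma$ be its Galois group.

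\subsubsection{Stable models}
A \emph{base} is a normal integral projective $\ZZ_{(p)}$-scheme $S$ with an embedding $\kappa(S)\subset K_0^a$. Bases form a filtered system. Its limit is the space of valuation rings of $K_0^a$ containing the image of $\ZZ_{(p)}$.

Let $T_0\subset\PP^1(K_0^a)$ be a finite set of at least three points, containing $\infty$ and the branch points, and let $T\supseteq T_0$ be finite. Over any large enough base, $(C,\varphi^{-1}(T))$ extends to a stable pointed curve $\cC_T\to S$, see \cite[2.24]{dJ1}. The extension is unique, so $\Gamma$ acts on it. A point of a fiber is \emph{ordinary} if it is smooth and unmarked.

\begin{lem}\label{quotlem}
No element of $\Gamma$ swaps the branches at a node. The quotient $\cP_T=\cC_T/\Gamma$ is a nodal curve of genus zero, marked by disjoint sections indexed by $T$. The map $\cC_T\to\cP_T$ takes nodes, marks and ordinary points to points of the same kind, and it separates the two branches at a node.
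\end{lem}
\begin{proof}
This is close to \cite[\S4]{dJ2}. Let $A$ be a completed strict local ring of $S$. The completed ring at a node is $A[[u,v]]/(uv-a)$ with $a\ne0$, and $u,v$ are unique up to units and order \cite{FKato}.

If $\gamma\in\Gamma$ swaps the branches, then $\gamma u=\epsilon v$ and $\gamma v=\epsilon^{-1}u$ for a unit $\epsilon$. The fixed locus is cut out by the single equation $u=\epsilon v$, so it is finite and surjective over $\Spec(A)$. Thus a ramification point of $\varphi$ specializes to the node. This is impossible because ramification points are marked.

So the inertia group of the node, say of order $e$, multiplies $u$ and $v$ by units. Let $U,V$ be their norms. The ring $A[[U,V]]/(UV-a^e)$ is normal, and the completed local ring is finite of generic degree $e$ over it. Hence it is the ring of invariants. In the same way, the invariants at a smooth point form the power series ring in the norm of a coordinate. The lemma follows.
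\end{proof}

\begin{lem}\label{marklem}
There is a finite set $T_1\supseteq T_0$ with the following property. Over any base on which the points of $\varphi^{-1}(T_1)$ extend to sections of $\cC_{T_0}$, these sections pass in each geometric fiber through

(a) an ordinary point of each irreducible component, and

(b) each ordinary point which is an isolated fixed point of an element of $\Gamma$.
\end{lem}
\begin{proof}
A valuation ring of $K_0^a$ is strictly henselian, so smooth points of the closed fiber lift to sections. Hence for each valuation ring some finite set satisfies (a) and (b) in the closed fiber. For a fixed finite set these conditions are constructible on a base. The space of valuation rings is compact in the constructible topology, so a finite union of such sets works for all valuation rings. Finally, each point of a base is the center of one of them.
\end{proof}

\subsubsection{Orientation}
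A geometric fiber of $\cP_T$ is a tree of projective lines, and it retracts onto each of its components $E'$. Let $\infty_{E'}$ be the image of the mark $\infty$ under this retraction. A mark lies \emph{below} $E'$ if its image differs from $\infty_{E'}$.

\begin{lem}\label{gammalem}
Assume that $T\supseteq T_1$.

(i) If $\gamma\in\Gamma$ fixes an ordinary point $x$ of a geometric fiber of $\cC_T$, then it acts trivially on the component $E$ through $x$.

(ii) Each component of a geometric fiber of $\cP_T$ has a mark below it.
\end{lem}
\begin{proof}
We use the contraction $\cC_T\to\cC_{T_0}$. A contracted component is a projective line with at least three special points. Either one or two of its nodes lead towards the non-contracted components. If there are two, they correspond to the branches at a node of $\cC_{T_0}$.

(i) Suppose that $E$ is not contracted. Then $x$ is the only preimage of an ordinary point of $\cC_{T_0}$, and this point lies on none of the new sections. So the claim follows from Lemma~\ref{marklem}(b).

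Suppose that $E$ is contracted. By Lemma~\ref{quotlem} for $T_0$, the element $\gamma$ fixes a node of $E$. It also fixes $x$, so it acts on $E$ as multiplication by a constant $\zeta$. If $\zeta\neq1$, then the fixed locus of $\gamma$ is \'etale over $S$ at $x$. Then $x$ is a specialization of a ramification point and is marked, a contradiction.

(ii) Otherwise there is a leaf $E'$ of the tree whose only special point is one node. Let $E$ be a component over $E'$. It has no marks, and its stabilizer in $\Gamma$ permutes its nodes transitively. By the first paragraph $E$ is not contracted. By Lemma~\ref{marklem}(a) one of its nodes maps to an ordinary point of $\cC_{T_0}$, and hence they all do. Then the image of $E$ is a component with no special points, which is absurd.
\end{proof}

\subsubsection{Hasse derivatives}
For a polynomial $f$ define $f^{[j]}$ by $f(t+z)=\sum_jf^{[j]}(t)z^j$. Roots are counted with multiplicities, and $1$ counts as a power of $p$.

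\begin{lem}\label{hasselem}
Let $f$ be a polynomial over an algebraically closed valued field of residue characteristic $p$. If a closed disc $|t-a|\le|b|$ contains a root of some non-zero $f^{[j]}$, then the number of roots of some non-zero $f^{[j']}$ in this disc is a power of $p$.
\end{lem}
\begin{proof}
Choose $h=f^{[j]}\ne0$ with the least positive number $n$ of roots in the disc. Thus the normalized reduction of $h(a+bz)$ has degree $n$. Write $n=p^em$ with $m$ prime to $p$, and set $i=n-p^e$. Then $\binom ni\equiv m$ modulo $p$, so $h^{[i]}$ is non-zero and has exactly $p^e$ roots in the disc. But $h^{[i]}$ is a constant multiple of $f^{[i+j]}$. Hence $n=p^e$.
\end{proof}

\begin{prop}\label{curveprop}
There are a finite set $T\supseteq T_0$, a finite normal extension $K_1/K_0$, and a base $S$ with $\kappa(S)\subset K_1$, such that $G_1=\Aut(L_0K_1/K_0(t))$ acts on $\cC_T\to S$ and the following holds. If $\sigma\in G_1$ fixes a geometric point $x$ of $\cC_T$, then

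(i) $\sigma$ does not swap the branches if $x$ is a node, and

(ii) $\sigma$ acts trivially on the component of the geometric fiber through $x$ if $x$ is ordinary.

The base can be replaced by any larger equivariant base with function field in $K_1$.
\end{prop}
\begin{proof}
Choose a non-zero $f\in K_0[t]$ vanishing on $T_1\setminus\{\infty\}$. Let $T$ consist of $\infty$ and the roots of all non-zero $f^{[j]}$. Choose $K_1$ and $S$ so that all objects above are defined over them and $\Aut(K_1/K_0)$ acts on $S$. By the uniqueness of stable models, $G_1$ acts on $\cC_T$. It acts on $\cP_T$ fixing the section $\infty$ and preserving the divisor of each $f^{[j]}$.

An automorphism of a tree of lines which fixes a mark cannot swap the branches at a node. So (i) follows from Lemma~\ref{quotlem}.

In (ii), let $E$ be the component through $x$, and let $x'\in E'$ be the images in $\cP_T$. The element $\sigma$ fixes the distinct points $x'$ and $\infty_{E'}$. So it acts on $E'$ as multiplication by a root of unity, whose order $\ell$ is prime to $p$.

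Choose a valuation ring of $K_0^a$ centered at the given point of $S$. Over it, the contraction onto $E'$ is a smooth model of $\PP^1$. So the marks below $E'$ are the points of $T$ in a closed disc. By Lemmas~\ref{gammalem}(ii) and \ref{hasselem}, the roots of some $f^{[j]}$ in this disc define a $\sigma$-invariant effective divisor on $E'\setminus\{\infty_{E'}\}$ whose degree is a power of $p$. This divisor avoids the ordinary point $x'$, so its degree is divisible by $\ell$. Hence $\ell=1$.

Thus $\sigma|_E$ is an automorphism over $E'$. The quotient of $E$ by its stabilizer in $\Gamma$ is purely inseparable over $E'$. Therefore $\sigma|_E=\gamma|_E$ for some $\gamma\in\Gamma$, and Lemma~\ref{gammalem}(i) finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{altth}}

\subsubsection{Reductions}
We use induction on the transcendence degree of $K/k$. For $K=k$ take $Y=B$. The claim is then de Jong's theorem \cite[Theorems 4.1 and 8.2]{dJ1}: an integral projective $\ZZ_{(p)}$-scheme has a regular projective alteration on which a given proper closed subset pulls back into a strict normal crossings divisor.

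In characteristic $p$, suppose that $L$ works for $\Phi^q$, where $q$ is a power of $p$. Then $L^{1/q}$ works for $\Phi$, by transport along the $q$-th power isomorphism. So we can assume that $\Phi$ is separable over $K$. Toroidal actions restrict to subgroups, so we can replace $K$ by the field generated by a separating transcendence basis. Thus $K=K_0(t)$ and $\Phi$ lies in a finite Galois extension $L_0/K$.

\subsubsection{The construction}
Choose $T_0$ containing the images of the zeros and poles of $\Phi$, and apply Proposition~\ref{curveprop}. We can assume that $\Phi\subset\kappa(\cC_T)$. Over a dense open subset $S^\circ$ the curve $\cC_T$ is smooth and the elements of $\Phi$ are invertible away from the marks. Embed $S$ in a projective space so that $S\setminus S^\circ$ lies in a coordinate hyperplane.

Apply the induction hypothesis to $K_0$ and to a finite set which generates $K_1/K_0$ and contains the ratios of the non-zero coordinates of $S$. This gives a normal extension $K'/K_0$. Put $L=L_0K'$.

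Given $\Psi$, the induction hypothesis and Remark~\ref{domrem} provide a toroidal model $Y'\to B$ of $K'/K_0$ with an equivariant morphism $Y'\to S$ which takes the interior of $Y'$ to $S^\circ$. Put $Y=\cC_T\times_SY'$. Its boundary is the union of the marks and the preimage of the boundary of $Y'$. Then $Y\to Y'$ is log smooth \cite{FKato}, the group $G=\Aut(L/K)$ acts on $Y$, and $\Phi\cup\Psi$ is monomial.

\subsubsection{The action is toroidal}
Let $y\in Y$ lie over $s\in Y'$, and let $\sigma\in G_y$. Then $\sigma$ acts trivially on $\oM_s$ and $\Sigma_s$. If $y$ is a node or a mark, then $\Sigma_y=\Sigma_s$, and $\oM_y$ is generated by $\oM_s$ and by the branches or the mark. So we are done by Proposition~\ref{curveprop}(i).

If $y$ is ordinary, then $\oM_y=\oM_s$ and $\Sigma_y$ is a strict localization of $Y\times_{Y'}\Sigma_s$. The smoothing parameters of the nodes lie in $I_s$. So the normalization of this curve is a disjoint union of smooth stable pointed curves over $\Sigma_s$. By Proposition~\ref{curveprop}(ii), $\sigma$ acts trivially on the closed fiber of the one which contains $y$. Automorphism schemes of stable curves are unramified, so $\sigma$ acts trivially on that whole curve. \qed

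\section{Degeneration of inertia}\label{stacksec}

\subsection{The statement}

\subsubsection{Setting}\label{setting}
Let $Y\to B$ be a toroidal model with a group $G$ of order $g$. We replace $B$ by an affine open subscheme on which the boundary components have equations $\pi_1,\dots,\pi_d$. We assume that $\kappa(B)$ contains the $g$-th roots of unity of $k$. Let $R\subset\cO(B)$ be the $\ZZ_{(p)}$-algebra that they generate, and let $Q$ be its fraction field. All elements of $Q^\times$ are monomial.

\begin{theor}\label{stackth}
There are an equivariant log blow-up $Y'\to Y$ and an integral Artin stack $\fX$, proper over $B$, with the following properties.

(i) The stabilizers of $\fX$ are infinitesimal, its coarse space is $Y'/G$, and $\fX\to Y'/G$ is an isomorphism over the interior.

(ii) There are a smooth toric variety $\SS$ over $\ZZ$ with torus $\TT'$, characters $z^{a_1},\dots,z^{a_d}$ which are regular on $\SS$, and a smooth $B$-morphism $\fX\to[\SS_B/\TT']$. Here
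\[
\SS_B=\{\pi_l=u_lz^{a_l},\ 1\le l\le d\}\subset B\times\GG_m^d\times\SS .
\]
The boundary of $\fX$ is the preimage of the toric boundary. In particular, $\fX$ is regular and log smooth over $B$.
\end{theor}

The proof occupies the rest of this section.

\subsection{Preparation}
A boundary component is \emph{vertical} if its generic point has characteristic $p$, and \emph{horizontal} otherwise. In equal characteristic all components are vertical. We write $P_E$ for the group $P_y$ at the generic point of a component $E$. Thus $P_E=1$ if $E$ is horizontal.

\begin{lem}\label{preplem}
After an equivariant log blow-up the log structure of $Y$ is Zariski and the following hold. Here $\mathbf E_1,\dots,\mathbf E_r$ are the $G$-orbits of boundary components, viewed as reduced divisors.

(a) Each $\mathbf E_i$ is a disjoint union of components. There are divisors $e_i$ of $g$ such that $D_i=e_i\mathbf E_i$ is Cartier and each $G_y$ acts trivially on the fiber of $\cO(D_i)$ at $y$.

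(b) For a component $E$ of $\mathbf E_i$, the order of the cyclic group $G_E/P_E$ is $e_i$ if $E$ is horizontal. It is the prime-to-$p$ part of $e_i$ if $E$ is vertical.

(c) Each element of $P_y$ other than $1$ lies in $P_E$ for a vertical component $E$ through $y$.

(d) Suppose that a horizontal component $E$ meets a vertical component $E'$, and let $Z_E$ be the Sylow $p$-subgroup of $G_E$. Then $Z_E\subset P_{E'}$, and each idempotent $\varepsilon\in Q[Z_E]$ satisfies $\ord_{E'}(\varepsilon f)\ge\ord_{E'}(f)$ for all $f\in\kappa(Y)$.
\end{lem}
\begin{proof}
Log regular schemes have a functorial resolution by log blow-ups, see \cite{Niziol} and \cite[Exp.~VIII, \S3.4]{IT}. After a further barycentric subdivision \cite[7.2]{dJ1} we reach a regular model $Y_0$ whose boundary has strict normal crossings and on which conjugate components are disjoint. We claim that any fine enough equivariant subdivision of its cone complex satisfies (c) and (d).

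For $\sigma\neq1$ of $p$-power order, the points of characteristic $p$ fixed by $\sigma$ form a closed union of boundary strata. Make its ideal invertible. By Lemma~\ref{torlem}(ii) the preimage is a divisor which $\sigma$ fixes pointwise. This gives (c).

For (d), make the ideal $(I_\Sigma,g)$ invertible for each closed stratum $\Sigma\subset Y_0$ whose generic point has characteristic zero. Let $\Sigma$ be the image of $E$. Near a point of $E\cap E'$ the ideal $I_\Sigma$ vanishes on $E$, while $g$ does not. So $I_\Sigma$ is divisible by $g$ there.

Any $\sigma\in Z_E$ acts trivially on $\Sigma$. Let $f$ be a local function and $x^m$ a Laurent monomial on $Y_0$. Then
\[
\sigma(fx^m)\equiv\psi_m(\sigma)fx^m\pmod{g\,x^m\cO_{E'}},
\]
where $\psi_m$ is a character of $Z_E$ with values in $R^\times$. Hence $\varepsilon(fx^m)\in x^m\cO_{E'}$. Up to a $Z_E$-invariant unit of $\cO_{E'}$, each $h\in\kappa(Y)^\times$ is a sum of elements $fx^m$ with $\ord_{E'}(x^m)\ge\ord_{E'}(h)$. This proves the inequality. Since $g\equiv0$ and $\psi_m\equiv1$ on $E'$, it also shows that $Z_E\subset P_{E'}$.

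It remains to arrange (a) and (b). For $y\in Y_0$ let $N_y$ be the lattice dual to $\oM_y^\gp$. Identify the roots of unity in $R$ with a subgroup of $\QQ/\ZZ$. The characters then embed $G_y/P_y$ in $N_y\otimes\QQ/\ZZ$. Let $N'_y\subset g^{-1}N_y$ be the lattice generated by $N_y$ and by these subgroups for $y$ and all its generizations.

The prime-to-$p$ part of $N'_y/N_y$ is that of $G_y/P_y$. Its $p$-part comes from the largest face of the cone on which $p$ is invertible, and it is trivial in equal characteristic. So by Lemma~\ref{torlem}(iii) the lattices $N'_y$ are compatible with faces. They define a $G$-invariant integral structure $N'$ on the cone complex.

Choose an equivariant projective subdivision which is regular for $N'$ and fine enough for (c) and (d), see \cite{KKMS}. Let $D_i$ correspond to the piecewise linear function which equals $1$ at the primitive $N'$-vectors of the rays in the $i$-th orbit and vanishes on the other rays. Then $e_i$ is the index of $N$ in $N'$ along such a ray. Locally $D_i$ is given by a monomial $x^m$ with $m$ integral on $N'_y$, and then $\chi_m=1$. This gives (a), and (b) follows from Lemma~\ref{torlem}(ii).
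\end{proof}

From now on we assume that $Y$ satisfies Lemma~\ref{preplem}.

\subsection{Invariant equations of the boundary}

\subsubsection{The scheme $\hY$}
Let $m$ be the prime-to-$p$ part of $g$. Fix a power $q\ge2g$ of $p$ such that $g$ divides $mq$. Put
\[
(m_i,c_i)=(m,mq)\ \text{ if $\mathbf E_i$ is vertical},\qquad (m_i,c_i)=(g,g)\ \text{ if $\mathbf E_i$ is horizontal},
\]
and $b_i=c_i/e_i$. Note that $b_i\ge2m$ in the vertical case. Define
\[
\hY=\Spec_Y\bigoplus_{n\in\ZZ^r}\cO_Y\Big(\Big\lfloor\sum_i\frac{n_i}{b_i}\mathbf E_i\Big\rfloor\Big)\lambda^n .
\]
The group $G$ acts on $\hY$ fixing the functions $\lambda_i$. The torus $\TT=\GG_m^r$ acts by rescaling them.

Near a point lying on components $E_i\subset\mathbf E_i$, $i\in I$, the morphism $\hY\to Y$ is given by the monoid
\[
\{(x,n)\in\oM^\gp\oplus\ZZ^r:\ b_i\ord_{E_i}(x)+n_i\ge0\text{ for }i\in I\}.
\]
This is the sum of a free abelian group and of the monoid $\NN^I$ generated by the $\lambda_i$. Hence $\hY$ is regular with boundary $\lambda_1\cdots\lambda_r=0$. Also $\hY\to Y$ is log smooth, and the forms ${\rm dlog}\,\lambda_i$ are a basis of its log differentials. The stack $[\hY/\TT]$ is a root stack, proper and quasi-finite over $Y$.

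We use the same letter for a component $E\subset\mathbf E_i$ and for the component of $\hY$ over it. The order along the latter is
\[
v_E\Big(\sum_n f_n\lambda^n\Big)=\min_n\big(b_i\ord_E(f_n)+n_i\big).
\]
Each $G$-invariant monomial function on $Y$ is a unit of $\hY$ times some $\lambda^n$. This applies to the elements of $Q^\times$, and it gives $\pi_l=u_l\lambda^{a_l}$ with $G$-invariant units $u_l$.

\subsubsection{The chart}\label{chartsec}
Let $\cB\subset B\times\GG_m^d\times\AA^r$ be given by the equations $\pi_l=u_l\lambda^{a_l}$. It is log smooth over $B$, with basis ${\rm dlog}\,\lambda_i$. These forms are part of a basis of the log differentials of $\hY/B$. So the strict morphism $\hY\to\cB$ is log smooth by \cite[3.12]{Kato1}, and hence it is smooth.

\subsubsection{Inertia on $\hY$}\label{inertiasec}
Let $\mu_i\subset\TT(R)$ be the group of $m_i$-th roots of unity in the $i$-th factor. Put $\mu=\prod_i\mu_i$ and $\mu_I=\prod_{i\in I}\mu_i$.

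Let $H_E$ be the inertia group of a component $E\subset\mathbf E_i$ of $\hY$ in $G\times\mu_i$. An element $(\sigma,\zeta)$ lies in $H_E$ if and only if $\sigma\in G_E$ and $\sigma$ acts on a uniformizer of $E\subset Y$ by the character value $\zeta^{b_i}$. By Lemma~\ref{preplem}(b) there is an exact sequence
\[
1\to P_E\to H_E\to\mu_i\to1 .
\]
Since $H_E$ fixes $\pi_l$ and $u_l|_E$, the $i$-th entry of each $a_l$ is divisible by $m_i$.

Now fix $y\in\hY$, and let $E_i$, $i\in I$, be the components through it. Let $P$ be the inertia group of $y$ in $G$. It equals $P_{y_0}$, where $y_0\in Y$ is the image of $y$. Let $H$ be the inertia group of $y$ in $G\times\mu_I$. The subgroups $H_{E_i}$ are normal in $H$, and $H/P=\mu_I$. Moreover
\begin{equation}\label{comm}
[H_{E_i},H]\subset H_{E_i}\cap G=P_{E_i}.
\end{equation}
In particular, $H_{E_i}$ is central if $E_i$ is horizontal.

The group $H$ has a normal Sylow $p$-subgroup. Choose a complement $A'$ to it, by the Schur--Zassenhaus theorem. Put $A_i=A'\cap H_{E_i}$ if $E_i$ is vertical, and $A_i=H_{E_i}$ if $E_i$ is horizontal. Then
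\[
H=P\rtimes A,\qquad A=\prod_{i\in I}A_i\cong\mu_I .
\]
Any two such choices of $A$ are conjugate under $P$. The group $A$ acts on the $\lambda_i$ through $\mu_I$, so each of its characters occurs on a monomial $\lambda^n$.

We work on a small $H$-stable affine neighborhood $\Spec(O)$ of $y$ which meets no other boundary components.

\subsection{The equivariant sheaf}

\subsubsection{Orders of operators}\label{ordersec}
Let $E\subset\mathbf E_i$ be a component. For $\xi\in Q[P_E]$ put
\[
w_E(\xi)=\min_{f\in\kappa(Y)^\times}\big(v_E(\xi f)-v_E(f)\big).
\]
Write an arbitrary $\xi\in Q[G]$ as $\sum_j\xi_j\tau_j$, where $\xi_j\in Q[P_E]$ and the $\tau_j$ represent $P_E\backslash G$. Put $w_E(\xi)=\min_jw_E(\xi_j)$. Then $w_{\sigma E}(\sigma\xi)=w_E(\xi)$, and we have the following properties.

\begin{itemize}
\item[(W1)] If $\eta$ is supported on the stabilizer of $E$, then $w_E(\eta\xi)\ge w_E(\eta)+w_E(\xi)$ and $v_E(\eta h)\ge w_E(\eta)+v_E(h)$ for $h\in\kappa(\hY)$. This holds because $P_E$ is normal in the stabilizer.
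\item[(W2)] We have $w_E\ge0$ on $R[G]$. We have $w_E\ge b_i$ on the right ideal generated by the elements $\tau-1$ with $\tau\in P_E$, because $\tau f/f\equiv1$ on $E$.
\item[(W3)] The difference between $w_E(\xi)$ and the least order $v_E$ of a coefficient of $\xi$ is bounded. This follows from the independence of characters and Cramer's rule. If $E$ is horizontal, then $w_E(\xi)=0$ for all $\xi\ne0$.
\item[(W4)] Let $\overline A$ be the image of $A$ in $G$. Each idempotent of $Q[\overline A]$ has $w_{E_i}\ge0$ for all $i\in I$. Indeed, the primitive ones are products of elements of $R[\overline A]$ and of idempotents as in Lemma~\ref{preplem}(d).
\end{itemize}

\begin{lem}\label{gradlem}
We have $O=\bigoplus_n\lambda^nO^A$, where $n\in\ZZ^I$ and $0\le n_i<m_i$.
\end{lem}
\begin{proof}
On an element $f\lambda^n$, an idempotent of $Q[A]$ acts as an idempotent of $Q[\overline A]$ or as zero. By (W1), (W4) and normality, it preserves $O$. So $O$ is the sum of its $A$-eigenspaces. Since $A_i$ acts trivially on $E_i$, an eigenvector on which $A_i$ acts non-trivially is divisible by $\lambda_i$. The lemma follows by repeated division.
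\end{proof}

\subsubsection{Bounded sections}
Let $\cE=\cO_{\hY}[1/\lambda]\otimes_QQ[G]$, where $1/\lambda$ means that all $\lambda_i$ are inverted. The group $G\times\TT$ acts on the first factor, and $G$ also acts on the second factor by left multiplication.

A \emph{homogeneous section} is a section $\lambda^n\xi$ with $\xi\in Q[G]$. It is \emph{bounded at $y$} if $n_i+w_{E_i}(\xi)\ge0$ for all $i\in I$. Let $\cM_y$ be the $O$-module spanned by the bounded homogeneous sections. Let $\cV_y\subset\cM_y$ be spanned by those which are also $A$-invariant. By (W3) both modules are finitely generated. We have $\cV_y[1/\lambda]=\cE$, since $Q[G]$ is spanned by $A$-eigenvectors.

\begin{lem}\label{sheaflem}
The module $\cV_y$ is $H$-stable, and $H$ acts trivially on its fiber at $y$. The modules $\cV_y$ do not depend on the choice of $A$, and they glue to a coherent $G\times\TT$-equivariant subsheaf $\cV\subset\cE$.
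\end{lem}
\begin{proof}
Let $1\neq\sigma\in P$. Write $\sigma-1=\sum_\chi\eta_\chi$ with eigenvectors $\eta_\chi\in R[P]$ for conjugation by $A$. This is possible because the horizontal factors are central and the vertical ones have order prime to $p$. For each $\chi$ choose $n$, supported on the vertical indices and with $0\le n_i<m$, such that $\lambda^{-n}\eta_\chi$ is $A$-invariant.

Let $J_i$ be the kernel of $R[P]\to R[P/P_{E_i}]$. By \eqref{comm} the group $A_i$ acts trivially on $P/P_{E_i}$. So $\eta_\chi\in J_i$ whenever $n_i\ne0$. By Lemma~\ref{preplem}(c) there is a vertical index $j$ with $\sigma\in P_{E_j}$, and then all $\eta_\chi$ lie in $J_j$. Since $b_i\ge2m$ for vertical $i$, property (W2) shows that $\lambda_j^{-m}\lambda^{-n}\eta_\chi$ is bounded. It is also $A$-invariant. By (W1) it takes the generators of $\cV_y$ to generators. Hence
\[
(\sigma-1)v\in\lambda_j\cV_y
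\]
for each generator $v$. This proves the first assertion. Independence of $A$ follows, because the choices are conjugate under $P$.

Let $y'\in\Spec(O)$ lie on the components with indices in $I'\subset I$. Then $\prod_{i\in I'}A_i$ is a valid choice of $A$ at $y'$, and the generators of $\cV_y$ are among those of $\cV_{y'}$. Conversely, decompose a generator of $\cV_{y'}$ into eigenvectors for $\prod_{i\notin I'}A_i$. By (W1) and (W4) the summands are still bounded at $y'$. Multiplying each of them by a suitable monomial in the $\lambda_i$ with $i\in I\setminus I'$, we get a generator of $\cV_y$. These monomials are units at $y'$, so the two modules agree near $y'$. Equivariance is clear from the construction.
\end{proof}

\subsection{The stack}

\subsubsection{Flattening}\label{flatsec}
Let $\AA'\to\AA^r$ be a projective toric modification, with charts $\Spec\ZZ[\Xi]$ for monoids $\Xi\subset\ZZ^r$. Put $\hY'=\hY\times_{\AA^r}\AA'$ and $O'=O[\lambda^\Xi]$. Let $\cV'$ be the image of the pullback of $\cV$ in the pullback of $\cE$.

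Any finite set of elements $c\lambda^n$ with $c\in Q^\times$ becomes totally ordered by divisibility on each chart of a fine enough modification. Apply this to the maximal minors of a finite generating set of $\cV_y$. By Cramer's rule, $\cV'$ is then free over $O'$, with a basis $v_1,\dots,v_g$ of $A$-invariant homogeneous sections.

Write $\sigma v_j=\sum_lM_{lj}(\sigma)v_l$ for $\sigma\in P$. Each function $M_{lj}\in\Map(P,O')$ is a monomial $\lambda^n$ times a $Q$-valued function. It is invariant under the action of $A$ on the source and the target. Apply the same argument to the products of the $M_{lj}$. After a further subdivision, the $O'$-algebra that they generate in $\Map(P,O')$ has a basis $\phi_1,\dots,\phi_{|P|}$ consisting of such products.

Finitely many neighborhoods $\Spec(O)$ cover $\hY$, so one modification works for all of them. We also choose it so that the toric variety $\SS$ with the charts $\Spec\ZZ[\Xi\cap\bigoplus_im_i\ZZ]$ is smooth. Its torus $\TT'$ is the quotient of $\TT$ by the group schemes of $m_i$-th roots of unity.

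\subsubsection{The degenerate group scheme}
Any product of the $M_{lj}$ is a combination of the $\phi_l$ with coefficients of the form $c\lambda^n$. These are $G$-invariant, and they are $A$-invariant by uniqueness. So
\[
\cG=\Spec\Big(\bigoplus_l(O')^H\phi_l\Big)
\]
is a closed subscheme of $\GL_g$, finite and free over $(O')^H$. Its generic fiber is a form of the subgroup $P\subset\GL_g$. Hence $\cG$ is a subgroup scheme.

\begin{lem}\label{actlem}
The action of $P$ on $O'$ induces an action of $\cG$ on $\Spec((O')^A)$.
\end{lem}
\begin{proof}
Let $\xi_l\in O'[1/\lambda][P]$ be the basis dual to $\phi_l$. Its elements are homogeneous and invariant under conjugation by $A$, and $\sigma f=\sum_l\xi_l(f)\phi_l(\sigma)$. It suffices to show that each $\xi=\xi_l$ preserves $O'$. The formula then defines the coaction, and the axioms hold by flatness because they hold generically.

By construction, left multiplication by $\xi$ preserves $\cV'$. Let $A_h$ be the product of the horizontal $A_i$, and decompose $Q[G]$ under left multiplication by its image in $G$. For a character $\psi$ let $n(\psi)$ be the horizontal exponent, with $0\le n(\psi)_i<m_i$, for which $\lambda^{n(\psi)}$ has the character $\psi^{-1}$. Let $\theta$ be the linear automorphism of $\cE$ which multiplies the $\psi$-part by $\lambda^{n(\psi)}$. It commutes with $P$, because $A_h$ is central in $H$. Boundedness along a horizontal component just means $n_i\ge0$, so
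\[
\cV_y\subset\theta\cM_y .
\]

Let $\overline{A'}$ be the image of $A'$ in $G$, and let $\varepsilon\in R[\overline{A'}]$ be the average of its elements. The $\psi$-parts of $\theta\varepsilon$ are $A$-invariant, and they are bounded by (W4). So $\theta\varepsilon\in\cV_y$. It follows that $\theta(\xi\varepsilon)=\xi\theta\varepsilon\in\theta(O'\cM_y)$, that is, $\xi\varepsilon\in O'\cM_y$.

Now apply the projection $Q[G]\to Q[P]$ which discards the coefficients outside $P$. It preserves boundedness, since $P$ contains each $P_{E_i}$. It takes $\xi\varepsilon$ to $\xi/|\overline{A'}|$, since $\overline{A'}\cap P=1$. Thus $\xi$ is an $O'$-combination of bounded homogeneous sections supported on $P$. By (W1) each of these preserves $O$. It commutes with the $\lambda_i$, so it preserves $O'$.
\end{proof}

\subsubsection{Definition of $\fX$}
Let $\Fr\to\hY'$ be the frame bundle of $\cV'$. It is quasi-projective and carries an action of $G\times\TT\times\GL_g$. Put
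\[
W=\Fr/(G\times\mu),\qquad \fX=[W/(\TT'\times\GL_g)].
\]
By \S\ref{inertiasec} the exponents $a_l$ are characters of $\TT'$, and the $u_l$ are invariant under $G\times\mu$. So we have an equivariant morphism $W\to\SS_B$.

\subsubsection{Smoothness}
We claim that $W\to\SS_B$ is smooth, and we check this over $y$. Let $\cB'=\cB\times_{\AA^r}\AA'$, so that $\SS_B=\cB'/\mu$. By Lemma~\ref{gradlem}, the smooth morphism $\Spec(O)\to\cB$ of \S\ref{chartsec} is the base change of $\Spec(O^A)\to\cB/\mu_I$ along the finite flat morphism $\cB\to\cB/\mu_I$. So $\Spec(O^A)\to\cB/\mu_I$ is smooth, and so is its base change $\Spec((O')^A)\to\cB'/\mu_I$.

The basis $v_1,\dots,v_g$ is $A$-invariant, so over $O'$ we have
\[
\Fr/A=\Spec((O')^A)\times\GL_g .
\]
By Lemma~\ref{actlem} the group scheme $\cG$ acts on this product, and its ring of invariants is that of $H$ on $\Fr$. The action is free, because $\cG$ is a closed subgroup of $\GL_g$. Therefore $\Fr/A\to\Fr/H$ is a $\cG$-torsor. By flat descent, $\Fr/H$ is smooth over $\cB'/\mu_I$.

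\'Etale locally over $y$, the quotient $\Fr/H$ coincides with $\Fr/(G\times\mu_I)$. The functions $\lambda_j$ with $j\notin I$ are units. So passing to the quotient by the remaining $\mu_j$ is a torsor under the same finite flat group scheme on the source and on the target. This proves the claim, and with it Theorem~\ref{stackth}(ii).

\subsubsection{Properness}
We can present $\AA'\to\AA^r$ as the normalized blow-up of an ideal generated by monomials in the $\lambda_i^{c_i}$. Since $\lambda_i^{c_i}$ generates the pullback of $\cO(-D_i)$, this ideal comes from a $G$-invariant monomial ideal on $Y$. Let $Y'$ be the corresponding log blow-up. Then $\hY'$ is finite over $\hY\times_YY'$. So the stack
\[
[\hY'/(G\times\TT)]=[\Fr/(G\times\TT\times\GL_g)]
\]
is proper and quasi-finite over $Y'/G$.

In particular, the action on $\Fr$ is proper. Since $\Fr\to W$ is finite and surjective, the action of $\TT'\times\GL_g$ on $W$ is proper too. So $\fX$ has finite diagonal. The displayed stack surjects onto $\fX$, so $\fX\to Y'/G$ is proper and quasi-finite.

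Over the interior $G$ acts freely and $W$ is a $\TT'\times\GL_g$-torsor over $Y'/G$. So $\fX\to Y'/G$ is an isomorphism there. The coarse space of $\fX$ exists by the Keel--Mori theorem. It is finite and birational over the normal scheme $Y'/G$, so it equals $Y'/G$.

\subsubsection{Stabilizers}
A geometric point of a stabilizer of $\fX$ lifts to an element $(\sigma,t,\gamma)$ of $G\times\TT\times\GL_g$ which fixes a geometric point of $\Fr$. Let $y\in\hY$ be the image of this point. Then $t_i=1$ for $i\notin I$.

If $x_i$ is a local equation of $D_i$, then $\lambda_i^{c_i}/x_i$ is a unit. Lemma~\ref{preplem}(a) gives $t_i^{c_i}=1$. For $i\in I$ the ratio $c_i/m_i$ is $1$ unless $y$ has characteristic $p$, and it is always a power of $p$. So $t_i^{m_i}=1$, and the image of $t$ in $\TT'$ is trivial.

Moreover, $(\sigma,t)$ comes from an element of $H$. By Lemma~\ref{sheaflem} it acts trivially on the fiber of $\cV$, and hence on the fiber of $\cV'$, which is a quotient of it. So $\gamma=1$. Thus the stabilizers are infinitesimal, and Theorem~\ref{stackth} is proved. \qed

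\section{Models over valuation rings}\label{valsec}

\subsection{Toric schemes}\label{toricsec}
Let $\kcirc$ be a valuation ring of $k$. By a \emph{toric $\kcirc$-scheme} we mean a normal separated model of finite type of a split torus, covered by spectra of algebras which are generated by monomials $cz^n$ with $c\in k^\times$. The following fact is standard in rank one.

\begin{lem}\label{normlem}
Let $A=\kcirc[c_1z^{n_1},\dots,c_sz^{n_s}]$. The integral closure of $A$ in the field $k(z)$ is a finite $A$-module spanned by monomials.
\end{lem}
\begin{proof}
The integral closure lies in $k[z^{\pm1}]$. It is graded, because the residue field is infinite. A monomial $cz^n$ is integral if and only if $n=\sum_jq_jn_j$ and $|c|\le\prod_j|c_j|^{q_j}$ for some rational $q_j\ge0$.

The vectors $q\ge0$ with $\sum_jq_jn_j=n$ form a rational polyhedron. The denominators of its vertices divide an integer $e$ which does not depend on $n$. Its recession cone is generated by integral relations, and these give constants which lie in $A$. So, up to a factor from $A$, we can take $q$ to be a vertex. Since $|k^\times|$ is divisible, each class of $q$ in $(e^{-1}\ZZ/\ZZ)^s$ contributes at most one generator.
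\end{proof}

\subsection{Proof of the Main Theorem}

\subsubsection{A model over $B$}
Let $K$ be the function field of $\cX_0$. Embed $\cX_0$ in $\PP^n_{\kcirc}$ so that no coordinate vanishes identically on it and $Z$ lies in a coordinate hyperplane. Let $\Phi\subset K^\times$ be the set of ratios of the coordinates.

Apply Theorem~\ref{altth} to get $L$ and $G$, and let $\Psi$ be the set of $|G|$-th roots of unity. By Remark~\ref{domrem} we obtain a toroidal model $Y\to B$ with a $G$-invariant morphism $Y\to\PP^n_B$. Since $B$ is projective, $\kappa(B)\subset k$ induces a morphism $\Spec(\kcirc)\to B$. Shrink $B$ around the image of the closed point as in \S\ref{setting}. Theorem~\ref{stackth} gives a stack $\fX_B$ over $\PP^n_B$.

\subsubsection{Base change}
Let $\SS^\circ$ be the normalization of the closure of the generic fiber in $\SS_B\times_B\Spec(\kcirc)$. The charts of this closure are generated by monomials, namely those of $\SS$ and the functions $(\pi_lz^{-a_l})^{\pm1}$. By Lemma~\ref{normlem}, $\SS^\circ$ is a toric $\kcirc$-scheme, finite over $\SS_B\times_B\Spec(\kcirc)$. Its generic fiber is open in the smooth toric variety $\SS_k$. Put
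\[
\fX=\fX_B\times_{[\SS_B/\TT']}[\SS^\circ/\TT'] .
\]
This stack is smooth over $[\SS^\circ/\TT']$ and finite over $\fX_B\times_B\Spec(\kcirc)$. So it is flat and proper, and its stabilizers are infinitesimal.

The generic fiber is integral with function field $L^G$. This field equals $K$ in characteristic zero, and it is purely inseparable over $K$ in characteristic $p$. By flatness the morphism $\fX\to\PP^n_{\kcirc}$ factors through $\cX_0$. The preimage of $Z$ lies in the boundary by Remark~\ref{domrem}. This proves (i).

\subsubsection{The projective model}
A flat $\kcirc$-scheme of finite type is finitely presented. So $\fX$ descends to a stack $\fX_1$, finite over $\fX_B\times_BB_1$, for some affine $B$-scheme $B_1$ of finite type with a morphism $\Spec(\kcirc)\to B_1$. The coarse space of $\fX_1$ is finite over $(Y'/G)\times_BB_1$, so it is projective over $B_1$. Let $\cX$ be the reduction of its base change to $\kcirc$.

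The morphism from a stack with finite inertia to its coarse space is a proper universal homeomorphism, so the same holds for $\fX\to\cX$. The morphism to $\cX_0$ factors through $\cX$, and $\cX$ has the function field $L^G$. In characteristic zero infinitesimal group schemes are trivial. So in this case $\fX_1$ coincides with its coarse space over $\QQ$, and $\fX_k=\cX_k$. This proves (ii) and (iii). \qed

\begin{rem}\label{etalerem}
(i) A representable \'etale morphism to $\fX$ induces isomorphisms of stabilizers, because they are connected. Such morphisms descend to the coarse space \cite[\S6]{Rydh}. Hence $\fX$ and $\cX$ have the same \'etale site. So local fundamental groups and nearby cycles of the projective scheme $\cX$ can be computed on the log smooth stack $\fX$. For the stack $[Y/G]$ this fails at every point with non-trivial inertia.

(ii) Since $\cX_0$ is arbitrary, the models $\cX$ are cofinal. So the space of valuations of $K$ over $\kcirc$ is the limit of the topological spaces of log smooth stacks with infinitesimal stabilizers. This is a weak substitute, valid in all dimensions, for the local uniformization of adic curves in \cite{HT}.
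\end{rem}

\begin{thebibliography}{KKMS}

\bibitem[AdJ]{AdJ} D. Abramovich and A. J. de Jong, \emph{Smoothness, semistability, and toroidal geometry}, J. Algebraic Geom. 6 (1997).

\bibitem[AK]{AK} D. Abramovich and K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. 139 (2000).

\bibitem[AOV]{AOV} D. Abramovich, M. Olsson and A. Vistoli, \emph{Twisted stable maps to tame Artin stacks}, J. Algebraic Geom. 20 (2011).

\bibitem[ALT]{ALT} K. Adiprasito, G. Liu and M. Temkin, \emph{Semistable reduction in characteristic 0}, arXiv:1810.03131.

\bibitem[Be]{Bergh} D. Bergh, \emph{Functorial destackification of tame stacks with abelian stabilisers}, Compos. Math. 153 (2017).

\bibitem[BP]{BP} F. Bogomolov and T. Pantev, \emph{Weak Hironaka theorem}, Math. Res. Lett. 3 (1996).

\bibitem[dJ1]{dJ1} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

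\bibitem[dJ2]{dJ2} A. J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier 47 (1997).

\bibitem[HT]{HT} K. H\"ubner and M. Temkin, \emph{Adic curves: stable reduction, skeletons and metric structure}, arXiv preprint, 2024.

\bibitem[IT]{IT} L. Illusie and M. Temkin, Expos\'es VIII and X, in \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).

\bibitem[FK]{FKato} F. Kato, \emph{Log smooth deformation and moduli of log smooth curves}, Internat. J. Math. 11 (2000).

\bibitem[K1]{Kato1} K. Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in \emph{Algebraic analysis, geometry, and number theory}, Johns Hopkins Univ. Press, 1989.

\bibitem[K2]{Kato2} K. Kato, \emph{Toric singularities}, Amer. J. Math. 116 (1994).

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

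\bibitem[La]{Larson} R. Larson, \emph{Hopf algebra orders determined by group valuations}, J. Algebra 38 (1976).

\bibitem[Ni]{Niziol} W. Nizio\l, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. 15 (2006).

\bibitem[OT]{OT} F. Oort and J. Tate, \emph{Group schemes of prime order}, Ann. Sci. \'Ecole Norm. Sup. 3 (1970).

\bibitem[PS]{PS} A. Perry and S. Schreieder, \emph{Resolution of singularities in large characteristic}, in \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

\bibitem[Ry]{Rydh} D. Rydh, \emph{Existence and properties of geometric quotients}, J. Algebraic Geom. 22 (2013).

\bibitem[T1]{Tinsep} M. Temkin, \emph{Inseparable local uniformization}, J. Algebra 373 (2013).

\bibitem[T2]{Tdist} M. Temkin, \emph{Tame distillation and desingularization by $p$-alterations}, Ann. of Math. 186 (2017).

\end{thebibliography}

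\end{document}
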